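\documentclass{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\rk}{rank}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\capf}{\mathsf{cap}}
\newcommand{\cupf}{\mathsf{cup}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BN}[1]{[\![#1]\!]}
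\newcommand{\Qbar}{\overline{Q}}

\begin{document}

\title{Khovanov homology for links in lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Khovanov homology with integer coefficients for links in every lens space $L(p,q)$. To a framed link and an integer $0\le n\le p/2$ we assign a finitely generated bigraded abelian group. These groups satisfy the unoriented skein exact sequence and reduce to ordinary Khovanov homology for links in a ball. Their Euler characteristics give the coordinates of the link in a basis of the Kauffman bracket skein module. They have a Bar-Natan deformation, which yields a Rasmussen invariant for knots in every homology class. The construction uses a derived category of 1-tangle diagrams in the annulus, and rests on a degree bound for morphisms between arcs that follow a line of slope close to $q/p$.
\end{abstract}


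\maketitle

\section{Introduction}

Khovanov homology refines the Jones polynomial of a link in $S^3$ to a finitely generated bigraded abelian group \cite{Khovanov}. For a framed link in another 3-manifold, the place of the Jones polynomial is taken by the class of the link in the Kauffman bracket skein module. Hoste and Przytycki showed that the skein module of the lens space $L(p,q)$ is free of rank $\lfloor p/2\rfloor+1$ over the ring $\Z[z^{\pm1}]$ of Laurent polynomials in the Kauffman variable \cite{HP}. A link in $L(p,q)$ therefore has $\lfloor p/2\rfloor+1$ Jones polynomials. In this paper we categorify all of them.

Fix coprime integers $p\ge 1$ and $q$. Let $V$ be a thickened annulus, and let $\gamma\subset\partial V$ be a simple closed curve that winds $p$ times longitudinally and $q$ times meridionally. We obtain $L(p,q)$ by gluing to $V$ a solid torus with meridian $\gamma$. Two points divide $\gamma$ into arcs $\gamma_0$ and $\gamma_1$, so a 1-tangle $T\subset V$ ending at these points has two closures $T\cup\gamma_0$ and $T\cup\gamma_1$. An invariant of links in $L(p,q)$ is the same thing as an invariant of links in $V$ that always takes the same value on these two closures.

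Our invariant is normalized on a family of links $B_0,B_1,\dots$. We take $B_0$ to be empty. For $m\ge1$, we obtain the knot $B_m$ by following a line on $\partial V$ of slope slightly greater than $q/p$ for $m$ longitudinal turns and joining its ends by a chord of a meridian disk. For $0<m<p$ these are the simple knots of Berge \cite{Berge}. We fix a framing of each $B_m$.

Let $R=\Z[H]$, and let $\BN{K}$ denote the complex of a framed link $K$ in a ball for the Frobenius algebra $R[x]/(x^2-Hx)$. Setting $H=0$ in $\BN{K}$ gives the Khovanov complex. We write $[h,j]$ for an upward shift of the homological and quantum gradings. We set $\rho_n=2$ if $2n=p$, and $\rho_n=1$ otherwise. Our main result is:

\begin{theorem}
\label{theorem:main}
Let $0\le n\le p/2$ be an integer. To each framed unoriented link $L$ in $L(p,q)$ one can assign a bounded complex $C_n(L)$ of finitely generated free graded $R$-modules, whose bigraded homotopy type is an isotopy invariant of $L$, such that:
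\begin{enumerate}
\item If $L_0$ and $L_1$ are the resolutions of a crossing of $L$ inside a ball, there is an exact triangle
\[
C_n(L_1)[\tfrac12,\tfrac12]\longrightarrow C_n(L)\longrightarrow C_n(L_0)[-\tfrac12,-\tfrac12].
\]
\item If $K$ lies in a ball disjoint from $L$, then $C_n(L\sqcup K)\simeq C_n(L)\otimes_R\BN{K}$.
\item We have $C_n(B_n)\simeq R^{\rho_n}$, and $C_n(B_m)\simeq0$ for $0\le m\le p/2$ with $m\ne n$.
\end{enumerate}
\end{theorem}

We define the \emph{Khovanov homology} $\Kh_n(L)$ to be the homology of $C_n(L)$ at $H=0$. It is a finitely generated bigraded abelian group. By (2) and (3), if $L$ lies in a ball then $\Kh_0(L)$ is its ordinary Khovanov homology and $\Kh_n(L)=0$ for $n>0$. In particular, the case $p=1$ is Khovanov's theory. In general we have:

\begin{corollary}
\label{corollary:skein}
The links $B_n$ for $0\le n\le p/2$ form a basis of the Kauffman bracket skein module of $L(p,q)$, and in this module
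\[
L=\sum_{0\le n\le p/2}\frac1{\rho_n}\Big(\sum_{h,j}(-1)^{h-j}z^{-2j}\rk \Kh_n^{h,j}(L)\Big)\,B_n .
\]
\end{corollary}

We also extend the theorems of Lee \cite{Lee} and Rasmussen \cite{Rasmussen}. We identify $H_1(L(p,q))$ with $\Z/p$ using the core of $V$.

\begin{theorem}
\label{theorem:lee}
\begin{enumerate}
\item The homology of $C_n(L)\otimes_R R[H^{-1}]$ is free, and its rank is the number of orientations of $L$ that represent the class $n\in\Z/p$.
\item For each field $\F$ there is an invariant $s(K)\in\Q$ of knots in $L(p,q)$ that equals the Rasmussen invariant over $\F$ for knots in a ball. If there is a smooth connected oriented cobordism of genus $g$ from $K$ to $K'$ in $L(p,q)\times[0,1]$, then $|s(K)-s(K')|\le 2g$.
\end{enumerate}
\end{theorem}

Extending Khovanov homology beyond $S^3$ is a long-standing problem. There are theories for interval bundles over surfaces \cite{APS}, for $\RP^3$ \cite{Gabrovsek}, for $S^2\times S^1$ and its connected sums \cite{Rozansky,Willis}, and, by recent work of Du, for connected sums of these manifolds \cite{Du1,Du2}. Rasmussen invariants have been defined in the same settings \cite{Du2,MMSW,MW}. Skein lasagna modules \cite{MWW} apply to links in the boundary of any 4-manifold, but they depend on the 4-manifold and need not be finitely generated even in a single bigrading \cite{ManWW}. To our knowledge, no finitely generated categorification of the skein module was known for any lens space with $p\ge3$.

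Lens spaces were proposed as the next case by Gabrov\v{s}ek \cite{Gabrovsek}. They are the goal of a program of Boozer \cite{Boozer-Fukaya}, which is based on a symplectic description of Khovanov homology \cite{HHHK}. As a test of that program, Boozer showed how to compute the reduced Khovanov homology of a link in $S^3$ from a 1-tangle diagram in the annulus \cite{Boozer}. We keep his point of view that the link should be presented as the closure of such a diagram, and, as in his complex, winding numbers will shift the homological grading. Our methods are algebraic, however, and we do not compare our groups with those predicted by the Fukaya category. We also do not compare them with Gabrov\v{s}ek's groups for $p=2$, or study their dependence on the chosen description of $L(p,q)$.

The construction has two steps. We consider a category $\calN$ of 1-tangles in $V$, which is generated by arcs $K_m$, $m\in\Z$, that follow a line of slope slightly greater than $q/p$. The first and main step is to produce a functor $S_n$ from $\calN$ to complexes that sends $K_n$ to $R$ and every other $K_m$ to zero. The obstructions to doing so vanish for reasons of degree. The second step is to average $S_n$ over the alternating words in the half twists along $\gamma_0$ and $\gamma_1$. The result factors through both closures. Long words carry any given tangle away from $K_n$, so only finitely many of them contribute.

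We use several ideas from elsewhere. Our categories are derived horizontal traces, as studied by Gorsky, Hogancamp, and Wedrich \cite{GHW} and, for Bar-Natan's categories, by Hogancamp, Rose, and Wedrich \cite{HRW-bordered}. The functors that move an endpoint around $\partial V$ are modeled on the polynomial representation of Cherednik's double affine Hecke algebra of type $A_1$ \cite{Cherednik}. The functor $S_n$ is built like an intermediate extension \cite{BBD}, with degree bounds that depend on a slope in the manner of stable envelopes \cite{Okounkov}. The averaging is a relative of the Kirby color of \cite{HRW-Kirby}.

Here is a guide to the remaining sections. Section \ref{sec:categories} sets up the categories, Section \ref{sec:complex} defines $C_n(L)$, and Section \ref{sec:example} works out an example. Section \ref{sec:twists} describes the action of the half twists on the arcs $K_m$. Section \ref{sec:proof} proves Theorem \ref{theorem:main} assuming that $S_n$ exists, and Sections \ref{sec:bounds} and \ref{sec:module} construct $S_n$. Theorem \ref{theorem:lee} is proved in Section \ref{sec:lee}. Appendix \ref{appendix:meridian} deals with signs and coherence.

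\section{Categories and functors}
\label{sec:categories}

A bigrading $(h,j)$ consists of a homological grading $h$, which differentials raise by one, and a quantum grading $j$. We allow $h,j\in\frac12\Z$ with $h-j\in\Z$. The word \emph{degree} on its own refers to $h$. We give $H$ the bigrading $(0,-2)$, and we let $A=R[x]/(x^2-Hx)$. As the value of a circle, $A$ has generators $1$ and $x$ in bigradings $(0,1)$ and $(0,-1)$.

Unless it is called additive, a \emph{category} is a small idempotent-complete stable $\infty$-category that is linear over perfect complexes of graded $R$-modules. Equivalently, it is a graded dg category over $R$ up to Morita equivalence. We formally adjoin the shift $[\frac12,\frac12]$. Functors are exact and linear, and $\Hom$, $\otimes$, and colimits are derived. A set of objects \emph{generates} the smallest subcategory that contains it and is closed under shifts, cones, and summands. A \emph{module} over a category is a functor from it to the derived category of graded $R$-modules.

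\subsection{Tangles in a rectangle}

Let $\bP_k(m,m')$ be Bar-Natan's additive category \cite{BN} of planar tangles in a rectangle with $m$ ends on the bottom, $m'$ on the top, and $k$ on the right side. Its morphisms are dotted cobordisms, where we write $x$ for a dot, modulo the following relations. A sphere is $0$, a dotted sphere is $1$, we have $x^2=Hx$, and a tube equals $x_1+x_2-H$, where $x_1$ and $x_2$ are dots on the two disks obtained by compressing it. Vertical stacking makes $\bB=\bP_0$ a bicategory and $\bP_k$ a $\bB$-bimodule. We write $D'D$ for $D'$ stacked on top of $D$.

A diagram $D$ has a complex $\BN{D}$ in the category $K^b\bP_k(m,m')$ of bounded complexes. Each crossing contributes the saddle
\[
D_0[-\tfrac12,-\tfrac12]\longrightarrow D_1[\tfrac12,\tfrac12],
\]
where the overpass turns left in $D_0$. The complex is invariant under the second and third Reidemeister moves, and a positive kink shifts it by $[-\frac12,-\frac32]$. Moving a dot through a crossing replaces $x$ by $H-x$, the homotopy being the reverse saddle.

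\subsection{Tangles in the annulus}

We identify $\partial V$ with $\Reals^2/\Z^2$. The first coordinate $\xi$ is the counterclockwise angle in the annulus. The second coordinate $\eta$ vanishes on the outer boundary circle of the annulus, and increasing it leads onto the upper face of $V$. We view the slices of $V$ with constant $\xi$ as round meridian disks. A \emph{1-tangle} is a tangle in $V$, possibly with closed components, whose ends are
\[
P=(0,0),\qquad Q=(\tfrac12,0).
\]
We let $\alpha$ and $\beta$ be the planar arcs parallel to the parts $0\le\xi\le\frac12$ and $\frac12\le\xi\le1$ of the outer circle. Cutting the annulus along the \emph{seam} $\xi=\frac34$ gives a rectangle, which we draw with $\xi$ increasing upward and with $P$ and $Q$ on the right side.

The trace $\Tr(\bP_k)$ is the colimit, taken among categories, of the cyclic bar construction
\[
[l]\longmapsto\bigoplus_{m_0,\dots,m_l}K^b\bB(m_0,m_1)\otimes\cdots\otimes K^b\bB(m_{l-1},m_l)\otimes K^b\bP_k(m_l,m_0).
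\]
We define
\[
\calA=\Tr(\bP_0),\qquad \calN=\Tr(\bP_2).
\]
A diagram of a link $L$ or a 1-tangle $T$ gives an object $[L]\in\calA$ or $[T]\in\calN$, namely the image of the complex of the cut diagram. This object is an iterated cone on the resolutions of the diagram. The 1-simplices of the bar construction give natural isomorphisms $[D'D]\cong[DD']$ for $D'$ in $K^b\bB$. Thus diagrams and dots can be moved across the seam, and up to isomorphism $[L]$ and $[T]$ are invariants of framed isotopy in $V$. We omit the brackets for planar diagrams.

\begin{lemma}
\label{lemma:connective}
The planar diagrams generate $\calN$, and the morphism complexes between them have cohomology in degrees $\le0$. The same bound holds in the quotient of $\calN$ by any subcategory generated by planar diagrams.
\end{lemma}

\begin{proof}
The functor that sends an additive $\infty$-category to its stable envelope is a symmetric monoidal left adjoint, and for an ordinary additive category it gives the bounded complexes, up to idempotent completion (see, for example, \cite{LMRSW}). We may therefore form the colimit among additive $\infty$-categories and pass to the stable envelope afterward. The objects of the additive colimit are summands of sums of quantum shifts of planar diagrams. The objects of an additive $\infty$-category generate its envelope and have no morphisms of positive degree there.

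A morphism complex in the quotient is the cone of a map from the two-sided bar complex over the deleted diagrams to the original morphism complex. Both of these lie in degrees $\le0$.
\end{proof}

Regluing the seam and filling the hole of the annulus gives a functor from $\calN$ to complexes of planar tangles in a disk. Hence there is a map of dg algebras
\begin{equation}
\label{eqn:augmentation}
\End_\calN(\alpha)\longrightarrow R[x]/(x^2-Hx)\xrightarrow{\ x\mapsto0\ }R .
\end{equation}

\subsection{Functors}

Attaching a tangle to the right side of the rectangle commutes with vertical stacking, so it induces a functor on traces. Cobordisms between such tangles induce natural transformations, and these satisfy Bar-Natan's relations. In particular, we have a functor $\capf:\calN\to\calA$ that joins $P$ to $Q$ along $\alpha$, and a functor $\cupf:\calA\to\calN$ that adds the arc $\alpha$. We also have a saddle, a birth, and a dotted birth
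\[
\mathsf s:\id\to\cupf\,\capf,\qquad \iota,\ \dot\iota:\id\to\capf\,\cupf .
\]
Let $\sigma$ be the autoequivalence of $\calN$ that attaches the half twist along $\alpha$ that is counterclockwise in the $(\xi,\eta)$-plane. The 0-resolution of this crossing is the identity, so up to shifts
\begin{equation}
\label{eqn:sigma}
\sigma\cong\cone(\mathsf s),\qquad \sigma\,\cupf\cong\cupf .
\end{equation}

We can \emph{drag} the end $Q$ of a tangle along a path in $\partial V\setminus P$, by attaching the trace of the path in a collar. We describe paths by their lifts to $\Reals^2\setminus\Z^2$. Let $X_+$ and $X_-$ be the paths from $(\frac12,0)$ to $(\frac32,0)$ that pass just above and just below $(1,0)$, and let $M$ be the straight path from $(\frac12,0)$ to $(\frac12,1)$. These generate $\pi_1(\partial V\setminus P,Q)$. On a diagram, $X_\pm$ extends the strand at $Q$ once around the outer boundary, passing over $(+)$ or under $(-)$ the strand at $P$. The path $M$ extends it by a loop that runs radially inward over all strands and returns under them.

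\begin{lemma}
\label{lemma:drag}
Each word $g$ in $X_+$, $X_-$, $M$, and their inverses gives an autoequivalence $g$ of $\calN$, with isomorphisms $g[T]\cong[gT]$ that commute with dots placed on $T$.
\end{lemma}

\begin{proof}
Moving the side point to the bottom identifies the left module $\bP_1(m,-)$ with the representable module $\bB(m+1,-)$. Stacking is therefore an equivalence $K^b\bP_1\otimes_{K^b\bB}K^b\bP_1\to K^b\bP_2$. The cyclic symmetry of the trace exchanges the two factors, and gives an autoequivalence $\omega$ of $\calN$ that rotates diagrams by half a turn. We set $X_-=\sigma\omega$ and $X_+=\sigma^{-1}\omega$. The functor $M$ is constructed in Appendix \ref{appendix:meridian}.
\end{proof}

\section{Chain complex $C_n(L)$}
\label{sec:complex}

First we describe the two closures. Let $r=q/p$ and $\Qbar=(\frac12,\frac r2)$. We identify tangles ending at $P$ and $\Qbar$ with 1-tangles by dragging along the segment from $\Qbar$ to $Q$. Let $\gamma_0$ be the segment from $(0,0)$ to $\Qbar$ and let $\gamma_1$ be the segment from $\Qbar$ to $(p,q)$, both framed by the surface $\partial V$. Our identification carries $\gamma_0$ to $\alpha$, and we set $\capf_0=\capf$, $\cupf_0=\cupf$, and $\sigma_0=\sigma$.

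Now drag $\Qbar$ along $\gamma_1$ to $\xi=p-\frac12$, then vertically to $\eta=q$, and then apply $\omega$. This carries $\gamma_1$ to $\alpha$. Let $g_1$ be the resulting autoequivalence of $\calN$, and set
\[
\capf_1=\capf\,g_1,\qquad \cupf_1=g_1^{-1}\cupf,\qquad \sigma_1=g_1^{-1}\sigma g_1 .
\]
The blackboard framing of the closure of $g_1T$ differs from the framing of $T\cup\gamma_1$ by a number of kinks that does not depend on $T$. We shift $g_1$ to cancel them. For $i=0,1$ we then have
\begin{equation}
\label{eqn:closures}
\capf_i[T]\cong[T\cup\gamma_i],
\end{equation}
and, up to shift, $\sigma_i$ acts on tangles as the counterclockwise half twist along $\gamma_i$. We read the subscripts of $\capf_i$, $\cupf_i$, and $\sigma_i$ modulo two.

Next we describe the arcs $K_m$. Let
\[
\ell(\xi)=r\xi+\epsilon\,(\xi-\tfrac12).
\]
Here $\epsilon>0$ is irrational. Each statement about $\ell$ will involve only a bounded range of $\xi$, and is meant for all sufficiently small $\epsilon$. The graph of $\ell$ contains $\Qbar$ and misses $\Z^2$. For $m\in\Z$, take the chord of the meridian disk $\xi=0$ that joins $P$ to the image of $(m,\ell(m))$, and drag its second end along the graph of $\ell$ to $\Qbar$. The result is the \emph{straight arc} $K_m$.

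We orient arcs from $P$ to $Q$. For an oriented diagram $T$ of writhe $w$, the object
\[
\langle T\rangle=[T][\tfrac w2,\tfrac{3w}2]
\]
does not depend on the framing, and its oriented resolution lies in degree zero. We write $K_m$ also for the object $\langle K_m\rangle$. Dragging the end of $K_n$ along the graph of $\ell$ to $\xi=n+\frac12$, and then vertically to $\eta=0$, turns $K_n$ into $\alpha$. So (\ref{eqn:augmentation}) makes $R$ a module over $\End(K_n)$. The following lemma is proved in Section \ref{sec:module}.

\begin{lemma}
\label{lemma:S}
For each $n\in\Z$ there is a module $S_n$ over $\calN$, unique up to isomorphism, such that $S_n(K_n)$ is the $\End(K_n)$-module $R$ and $S_n(K_m)=0$ for all $m\ne n$. Moreover, the objects $K_m$ generate $\calN$.
\end{lemma}

Finally we average $S_n$. We define modules $G_k$ over $\calA$, modules $\Phi_k=G_k\,\capf_k$ over $\calN$, and maps $f_k:\Phi_{k-1}\to\Phi_k$ by recursion. We start with
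\[
G_{-1}=0,\qquad G_0=S_n\,\cupf_0,\qquad f_0=0 .
\]
Given $f_k$, put $i=k+1$ and define
\begin{align*}
G_{k+1}&=\cone\big(G_{k-1}\xrightarrow{\ \iota\ }G_{k-1}\,\capf_i\,\cupf_i\xrightarrow{\ f_k\ }\Phi_k\,\cupf_i\big),\\
f_{k+1}&=\big(\Phi_k\xrightarrow{\ \mathsf s\ }\Phi_k\,\cupf_i\,\capf_i\longrightarrow G_{k+1}\,\capf_i\big),\\
\theta_k&=\big(G_{k-1}\xrightarrow{\ \dot\iota\ }G_{k-1}\,\capf_i\,\cupf_i\xrightarrow{\ f_k\ }\Phi_k\,\cupf_i\longrightarrow G_{k+1}\big).
\end{align*}
All these maps are homogeneous. To form the cone we shift the quantum grading of the source, and we then shift $G_{k+1}$ so that $f_{k+1}$ preserves the bigrading. Since $\mathsf s$ and $\dot\iota$ have the same bigrading, $\theta_k$ preserves the bigrading as well. Using the maps $\theta_k$ and $f_k$, we set
\[
F_0=\colim_k G_{2k},\qquad F_1=\colim_k G_{2k+1},\qquad \Phi=\colim_k\Phi_k .
\]
Given $0\le n\le p/2$ and a framed link $L$ in $L(p,q)$, we isotope $L$ into $V$ and define
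\[
C_n(L)=F_0[L]\oplus F_1[L],
\]
with one overall shift, independent of $L$, that places the generators of $C_n(B_n)$ in bigrading $(0,0)$.

\section{Example}
\label{sec:example}

The properties in Theorem \ref{theorem:main} are often enough for computations. Suppose that $0<q<p$ and $p\ge5$. Then $B_2$ is the closure in $V$ of the negative crossing $\tau$ on two strands, and we give it the blackboard framing. Let $L_k$ be the closure of $\tau^k$ for $k\ge1$. If $e$ denotes the planar tangle with two turnbacks, the usual simplification gives
\[
\BN{\tau^k}\simeq\big(e_k\to\cdots\to e_2\to e_1\to\id[\tfrac k2,\tfrac k2]\big),\qquad e_i=e[\tfrac k2-i,\ \tfrac k2-2i+1].
\]
The last two terms close up to a shift of $[B_2]$, and each of the other terms closes up to a contractible circle. The functor $C_2$ kills the circles and the functor $C_0$ kills $[B_2]$. Thus
\[
C_2(L_k)\simeq R[\tfrac{k-1}2,\tfrac{k-1}2],\qquad
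C_0(L_k)\simeq\big(\cdots\xrightarrow{2x-H}A\xrightarrow{\ 0\ }A\xrightarrow{2x-H}A\big),
\]
where the $k-1$ copies of $A$ have the shifts of $e_k,\dots,e_2$. The other $C_n(L_k)$ vanish. For $k=3$ we find
\[
\Kh_2(L_3)=\Z[1,1],\qquad
\Kh_0(L_3)=\Z[-\tfrac32,-\tfrac92]\oplus(\Z/2)[-\tfrac12,-\tfrac52]\oplus\Z[-\tfrac12,-\tfrac12].
\]
This lifts the relation $L_3=z^{-2}B_2+(z-z^9)B_0$ in the skein module.

\section{Half twists of straight arcs}
\label{sec:twists}

Let $\widehat B_m=B_m$ for $m\ge1$, and let $\widehat B_0$ be an unknot in a ball.

\begin{lemma}
\label{lemma:twists}
As unframed tangles and links in $V$, we have
\begin{align*}
\sigma_0K_m&=K_{-m}\quad\text{for }m\ge0, & K_m\cup\gamma_0&=\widehat B_{|m|}\quad\text{for all }m,\\
\sigma_1K_m&=K_{2p-m}\quad\text{for }m\le p, & K_m\cup\gamma_1&=\widehat B_{|m-p|}\quad\text{for all }m.
\end{align*}
\end{lemma}

\begin{proof}
Foliate $\partial V$ by lines in the irrational direction $v=(1,r+\epsilon)$. Let $P'$ and $Q'$ be points of $\partial V$, and let $t$ and $t'$ be real numbers such that $P'+tv$ and $Q'-t'v$ lie on the same meridian. Consider the curve that follows a leaf from $P'$ to $P'+tv$, then a chord to $Q'-t'v$, and then a leaf to $Q'$. If $P'$ and $Q'$ lie on different leaves, this curve is embedded for all $t$ and $t'$. After its interior is pushed into $V$, its isotopy class $K(P',Q',\nu)$ therefore depends only on $P'$, $Q'$, and $\nu=t+t'$. Reversing the curve shows that
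\begin{equation}
\label{eqn:reverse}
K(P',Q',\nu)=K(Q',P',-\nu).
\end{equation}
We have $K_m=K(P,\Qbar,\frac12-m)$. If we take $t=0$ and move $P'$ and $Q'$, with $\nu$ changing continuously, then the arc moves by an isotopy as long as the leaf segment from $Q'-\nu v$ to $Q'$ misses $P'$.

Move $\Qbar$ along $\gamma_i$ to a point $Q'=P+\delta$ close to $P$, where $\delta=(\delta_1,\delta_2)$ is rational. The segment misses $P$ throughout, because $\epsilon$ is small. The arc $K_m$ becomes $K(P,Q',\delta_1-m')$, where $m'=m-ip$. Closing the small gap gives $\widehat B_{|m'|}$, which proves the statements about closures.

If $m'=0$, the arc is a small trivial arc, and the half twist fixes it. Otherwise, the segment meets $P$ only when $\delta$ is a positive multiple of $-m'v$. The half twist rotates $\delta$ counterclockwise through the angle $\pi$. If $i=0$ and $m'>0$, then $\delta$ turns from the direction $(1,r)$ to the direction $-(1,r)$, and stops just short of $-v$. If $i=1$ and $m'<0$, then $\delta$ turns from $-(1,r)$ to $(1,r)$, and stops just short of $v$. In both cases the half twist takes the arc to $K(Q',P,-\delta_1-m')$. By (\ref{eqn:reverse}) this is $K(P,Q',\delta_1+m')$, so $m'$ has been replaced by $-m'$.
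\end{proof}

Let $W$ be the infinite dihedral group generated by the reflections $m\mapsto-m$ and $m\mapsto2p-m$. Each $w\in W$ is a unique alternating word in these reflections, and we let $\sigma_w$ be the corresponding word in $\sigma_0$ and $\sigma_1$.

\begin{lemma}
\label{lemma:finite}
If $0\le m\le p$, then $\sigma_wK_m\cong K_{w(m)}$ up to shift. For each object $N$ of $\calN$, we have $S_n(\sigma_wN)=0$ for all but finitely many $w\in W$.
\end{lemma}

\begin{proof}
Call $\sigma_0$ \emph{outward at $m$} if $m\ge0$, and call $\sigma_1$ \emph{outward at $m$} if $m\le p$. If one letter is outward at $m$, then the other is outward at the reflected index. By Lemma \ref{lemma:twists}, if the letter of $\sigma_w$ that acts first is outward at $m$, then $\sigma_wK_m\cong K_{w(m)}$ up to shift. Only finitely many $w$ satisfy $w(m)=n$. This proves the first statement, and also the second for $N=K_m$ with $0\le m\le p$.

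It suffices to prove the second statement for the generators $K_m$, and we use induction on $|m-p/2|$. We need only consider words $\sigma_w=\sigma_{w'}\sigma_i$ in which $\sigma_i$ is not outward at $m$. Let $m'$ be the reflection of $m$ that corresponds to $\sigma_i$. Then $|m'-p/2|<|m-p/2|$, and $K_m\cong\sigma_iK_{m'}$ up to shift. By (\ref{eqn:sigma}), the subcategory generated by $K_{m'}$ and $K_m$ is also generated by $K_{m'}$ and $\cupf_i\capf_iK_{m'}$, and it is preserved by $\sigma_i$. Hence it contains $\sigma_iK_m$. If $w'$ is long, then $S_n(\sigma_{w'}K_{m'})=0$ by induction, and $S_n(\sigma_{w'}K_m)=0$ because $\sigma_{1-i}$ is outward at $m$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

The next lemma explains the recursion of Section \ref{sec:complex}.

\begin{lemma}
\label{lemma:average}
There are isomorphisms $F_0\,\capf_0\cong\Phi\cong F_1\,\capf_1$ that preserve the bigrading. The module $\Phi$ has an exhaustive increasing filtration whose quotients are shifts of the modules $S_n\sigma_w$, with one quotient for each $w\in W$.
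\end{lemma}

\begin{proof}
Fix $k\ge0$, put $i=k+1$, and write $E=\cupf_i\capf_i$. We suppress shifts. The map $\mathsf s:\capf_i\to\capf_iE$ splits a circle from an arc, so neck cutting gives
\begin{equation}
\label{eqn:split}
\mathsf s=\dot\iota+\iota\circ(x-H),
\end{equation}
where $x$ is a dot on the arc. By naturality of $\mathsf s$, the map $f_{k+1}f_k$ is the composite
\[
\Phi_{k-1}\xrightarrow{\ \mathsf s\ }\Phi_{k-1}E\xrightarrow{\ f_k\ }\Phi_kE\longrightarrow\Phi_{k+1}.
\]
Since $\Phi_{k-1}=G_{k-1}\capf_i$, we can substitute (\ref{eqn:split}). The second term vanishes by the definition of $G_{k+1}$ as a cone. Thus $f_{k+1}f_k\simeq\theta_k\,\capf_i$, and taking colimits proves the first statement.

Equation (\ref{eqn:split}) also shows that $(\mathsf s,\iota):\Phi_{k-1}\oplus\Phi_{k-1}\to\Phi_{k-1}E$ is an isomorphism, because $(\dot\iota,\iota)$ is one. By (\ref{eqn:sigma}), the module $\cone(f_k)\,\sigma_i$ is the total cone of the square
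\[
\begin{array}{ccc}
\Phi_{k-1}&\xrightarrow{\ \mathsf s\ }&\Phi_{k-1}E\\
\downarrow&&\downarrow\\
\Phi_k&\xrightarrow{\ \mathsf s\ }&\Phi_kE .
\end{array}
\]
Canceling the upper left corner leaves the cone of $(\mathsf s,f_k\iota):\Phi_k\oplus\Phi_{k-1}\to\Phi_kE$, which is $\cone(f_{k+1})$. By induction,
\[
\cone(f_k)\cong\Phi_0\,\sigma_1\sigma_2\cdots\sigma_k .
\]
The module $\Phi_0=S_n\,\cupf_0\capf_0$ is an extension of $S_n\sigma_0$ by $S_n$. The words $\sigma_1\cdots\sigma_k$ and $\sigma_0\sigma_1\cdots\sigma_k$ for $k\ge0$ list each alternating word once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
We first prove finiteness. The values of $S_n$ on the generators of $\calN$ are perfect complexes, so all its values are perfect. By Lemmas \ref{lemma:finite} and \ref{lemma:average}, the same is true of $\Phi$. Since $F_i[L]\otimes A\cong\Phi(\cupf_i[L])$, the complex $C_n(L)$ is perfect. Finitely generated graded projective $R$-modules are free, so we can represent $C_n(L)$ by a bounded complex of finitely generated free modules, which is unique up to homotopy equivalence.

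Next we prove invariance. A generic isotopy in $L(p,q)$ crosses the core of the complementary solid torus finitely many times, and each crossing changes a link in $V$ by a band sum with $\gamma$. By shrinking the band, we can present this change as a move from $T\cup\gamma_0$ to $T\cup\gamma_1$ for some framed 1-tangle $T$. Equation (\ref{eqn:closures}) and Lemma \ref{lemma:average} give
\[
F_0[T\cup\gamma_0]\cong\Phi[T]\cong F_1[T\cup\gamma_1].
\]
There is an isotopy of $V$ that slides $\gamma$ along itself and exchanges $\gamma_0$ with $\gamma_1$. Applying the same formula to the image of $T$ under this isotopy gives $F_0[T\cup\gamma_1]\cong F_1[T\cup\gamma_0]$. The sum of the two isomorphisms is an isomorphism $C_n(T\cup\gamma_0)\cong C_n(T\cup\gamma_1)$.

Any ball can be isotoped to a standard position in $V$. Properties (1) and (2) then hold already in $\calA$, and they pass to $C_n$ because $F_0$ and $F_1$ are exact and linear.

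For (3), note that $[0,p]$ is a fundamental domain for $W$. Let $0\le m\le p$. By Lemmas \ref{lemma:finite} and \ref{lemma:average}, we have $\Phi(K_m)=0$ unless $m=n$. If $n>0$, then $n$ has trivial stabilizer, so $\Phi(K_n)$ is a shift of $R$. If $n=0$, then only the empty word and $\sigma_0$ contribute, so $\Phi(K_0)=\Phi_0(K_0)$ is a shift of $A$. By Lemma \ref{lemma:twists}, up to shifts we have
\[
F_0[\widehat B_m]\cong\Phi(K_m),\qquad F_1[\widehat B_m]\cong\Phi(K_{p-m}).
\]
Together with $C_n(\widehat B_0)\cong C_n(B_0)\otimes A$, this shows that for $m\le p/2$ the complex $C_n(B_m)$ vanishes if $m\ne n$, and is a sum of $\rho_n$ shifts of $R$ if $m=n$.

It remains to check that the two shifts agree when $2n=p$. Frame $K_n$. The knots $K_n\cup\gamma_0$ and $K_n\cup\gamma_1$ are isotopic in $V$ as unframed knots, and in $L(p,q)$ as framed knots. A framing is determined by its rational self-linking number, so they are isotopic in $V$ as framed knots. Both $F_0$ and $F_1$ take the value $\Phi[K_n]$ on this framed knot.
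\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:skein}]
By (1) and (2), the inner sum $\chi_n(L)$ satisfies $\chi_n(L)=z\chi_n(L_0)+z^{-1}\chi_n(L_1)$, and adding a trivial circle multiplies it by $-z^2-z^{-2}$. It is therefore a linear functional on the skein module. By (3) we have $\chi_n(B_m)=\rho_n\delta_{mn}$, so it is enough to show that the $B_m$ with $m\le p/2$ span.

The knot $B_m$ is a closed $m$-braid. In the skein module of $V$ it is thus a unit times $m$ parallel cores, plus terms with fewer cores. Hence the links $B_m$ for $m\ge0$ span. By Lemma \ref{lemma:twists}, the knots $\widehat B_m$ and $\widehat B_{|m-p|}$ are isotopic in $L(p,q)$, and $\widehat B_0$ is a multiple of $B_0$. So those with $m>p/2$ can be discarded.
\end{proof}

We still have to prove Lemma \ref{lemma:S}. This occupies the next two sections.

\section{Degree bounds for straight arcs}
\label{sec:bounds}

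In this section and the next we ignore quantum shifts, and we write $[h]$ for an upward shift in degree.

The \emph{winding number} $\nu(T)\in\frac12+\Z$ of an arc $T$ is the total change of $\xi$ along it, so $\nu(K_m)=\frac12-m$. We call $T$ \emph{monotone} if it is isotopic to an arc along which $\xi$ is strictly monotone. For $\nu\in\frac12+\Z$, let $Z_\nu$ be the planar diagram with $|\nu|-\frac12$ essential circles together with the arc $\alpha$ if $\nu>0$, or the arc $\beta$ if $\nu<0$. Every planar diagram is isomorphic in $\calN$ to a sum of copies of one $Z_\nu$.

\begin{lemma}
\label{lemma:monotone}
If $T$ is a monotone arc with winding number $\nu$, then $\langle T\rangle$ is an iterated cone on one copy of $Z_\nu$, which lies in degree zero, and shifts of objects $Z_\mu$ with $|\mu|<|\nu|$ and $\mu\equiv\nu\pmod2$.
\end{lemma}

\begin{proof}
The minimal intersection numbers of $Z_\mu$ with the radial segments $\xi=\frac14$ and $\xi=\frac34$ are $|\mu+\frac12|$ and $|\mu-\frac12|$, whose sum is $2|\mu|$. A monotone diagram of $T$ consists of braids on $|\nu+\frac12|$ and $|\nu-\frac12|$ strands in the two halves of the annulus. Its oriented resolution is $Z_\nu$. Every other resolution has a turnback in one of the braids. After we delete contractible circles, its two minimal intersection numbers therefore have the same parities as before and a smaller sum.
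\end{proof}

\begin{lemma}
\label{lemma:writhe}
Let $g$ be a word as in Lemma \ref{lemma:drag} in which the exponents of $M$ sum to $t$. There is a constant $\kappa$ such that $g\langle T\rangle\cong\langle gT\rangle[t\,\nu(T)+\kappa]$ for every arc $T$.
\end{lemma}

\begin{proof}
In the rectangle, an overpass heading up and an underpass heading left form a positive crossing. The move $X_\pm$ therefore adds one crossing of sign $\pm$, and it raises $\nu$ by one. The loop added by $M$ crosses each upward strand twice negatively and each downward strand twice positively. So $M$ changes the writhe by $-2(\nu-\frac12)$, and it preserves $\nu$. It follows that $g$ changes the writhe by $-2t\,\nu(T)$ plus a constant.
\end{proof}

For a complex $C$ of graded $R$-modules, we write $C\preceq d$ if its cohomology vanishes in degrees greater than $d+1$, and every class of degree $d+1$ is killed by a power of $H$. This condition is preserved by extensions, direct sums, filtered colimits, and downward shifts.

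Let $\phi$ be an antiderivative of $\ell$. For distinct integers $a\equiv b\pmod2$, define
\[
d(a,b)=\text{the largest even integer strictly less than }\phi(a)-\phi(b).
\]
For distinct integers $a$, $b$, $c$ of the same parity, the definition gives
\begin{equation}
\label{eqn:d}
d(a,b)+d(b,c)\le d(a,c),\qquad d(a,b)+d(b,a)\le-2 .
\end{equation}

\begin{lemma}
\label{lemma:bound}
Let $a\ne b$ be integers of the same parity. In the quotient of $\calN$ by the objects $K_m$ with $m$ strictly between $a$ and $b$ and of that parity, the algebras $\End(K_a)$ and $\End(K_b)$ have cohomology in degrees $\le0$, and
\[
\Hom(K_a,K_b)\preceq d(a,b),\qquad \Hom(K_b,K_a)\preceq d(b,a).
\]
\end{lemma}

\begin{proof}
We may write $a=c-k$ and $b=c+k$ with $k\ge1$. Let $t$ be either $\lfloor\ell(c)\rfloor$ or $\lceil\ell(c)\rceil$. Let $g'$ drag the end $Q$ vertically to $\Qbar$, along the graph of $\ell$ to $\xi=c-\frac12$, and then vertically to $\eta=t$. Let $g$ be the same with $c+\frac12$ in place of $c-\frac12$. We can choose the words so that
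\[
g=X_+g'\ \text{ if }t=\lfloor\ell(c)\rfloor,\qquad g=X_-g'\ \text{ if }t=\lceil\ell(c)\rceil .
\]
The arcs $g'K_m$ and $gK_m$ are obtained from a chord by dragging along a path that is weakly monotone in $\xi$. They are therefore monotone, with winding numbers $c-\frac12-m$ and $c+\frac12-m$.

As $m$ runs over the indices strictly between $a$ and $b$, each of these winding numbers runs over all $\mu$ in one class modulo two with $|\mu|\le k-\frac32$. By Lemma \ref{lemma:monotone} and induction on $|\mu|$, each of $g'$ and $g$ identifies our quotient with the quotient of $\calN$ by the corresponding planar diagrams $Z_\mu$. In these two quotients we have, respectively,
\[
\langle g'K_a\rangle\cong Z_{k-1/2},\qquad \langle gK_b\rangle\cong Z_{1/2-k}.
\]
The statement about endomorphisms now follows from Lemma \ref{lemma:connective}.

Write $Z=Z_{k+1/2}$ and $Z'=Z_{1/2-k}$. The functor $X_\pm$ carries the first quotient to the second, so in the second we have $\langle gK_a\rangle\cong\langle X_\pm Z_{k-1/2}\rangle$. The diagram $X_\pm Z_{k-1/2}$ has a single crossing, of sign $\pm$. Its oriented resolution is $Z$ and its other resolution is $Z'$. The composite of saddles $Z'\to Z\to Z'$ splits a circle from the arc and merges it back. By neck cutting it equals $2x-H$, whose square is $H^2$.

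Suppose first that $t=\lfloor\ell(c)\rfloor$. Then $\langle gK_a\rangle$ is $Z\to Z'$, in degrees $0$ and $1$. Hence $\Hom(\langle gK_b\rangle,\langle gK_a\rangle)$ is the total complex of
\[
\Hom(Z',Z)\longrightarrow\Hom(Z',Z'),
\]
with the second term shifted up by one. By Lemma \ref{lemma:connective}, it has no cohomology in degrees greater than one, and its cohomology in degree one is the cokernel of the map on degree zero cohomology. This cokernel is killed by $H^2$. So the complex is $\preceq0$. By Lemma \ref{lemma:writhe}, we have $g\langle K_m\rangle\cong\langle gK_m\rangle[-tm+\kappa']$ with $\kappa'$ independent of $m$. Therefore
\[
\Hom(K_b,K_a)\preceq(b-a)\lfloor\ell(c)\rfloor .
\]

Suppose next that $t=\lceil\ell(c)\rceil$. Then $\langle gK_a\rangle$ is $Z'\to Z$, in degrees $-1$ and $0$. Hence $\Hom(\langle gK_a\rangle,\langle gK_b\rangle)$ is the total complex of $\Hom(Z,Z')\to\Hom(Z',Z')$, which is $\preceq0$ for the same reasons. Therefore
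\[
\Hom(K_a,K_b)\preceq(a-b)\lceil\ell(c)\rceil .
\]

Both bounds are even. Since $\ell$ is linear, we have $\phi(b)-\phi(a)=(b-a)\ell(c)$. Since $\ell(c)$ is not an integer, the two bounds are strictly less than $\phi(b)-\phi(a)$ and $\phi(a)-\phi(b)$, respectively.
\end{proof}

\section{Module $S_n$}
\label{sec:module}

The category $\calN$ is the direct sum of two categories, according to the parity of the number of points on the seam. The arcs $K_m$ are monotone and realize every winding number. By Lemmas \ref{lemma:connective} and \ref{lemma:monotone}, those with $m\equiv n\pmod2$ generate one summand and the rest generate the other. We set $S_n=0$ on the second summand, and from now on all indices lie in $n+2\Z$.

For a finite interval $J$ of indices, let $\calN_J$ be the subcategory generated by the $K_m$ with $m\in J$. A module $S$ over $\calN_J$ has two extensions to any larger subcategory:
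\[
\Ind_JS\,(N)=\Hom(-,N)\otimes_{\calN_J}S,\qquad \Coind_JS\,(N)=\Hom_{\calN_J}(\Hom(N,-),S).
\]
They are the left and right adjoints of restriction, and both restrict to $S$. If $b$ is an index adjacent to $J$, then a module over $\calN_{J\cup\{b\}}$ that vanishes on $\calN_J$ is the same as a module over the dg algebra $\End_{\calN/\calN_J}(K_b)$.

When $n\in J$, we call a module $S$ over $\calN_J$ \emph{good} if $S(K_n)$ is the $\End(K_n)$-module $R$ and $S(K_m)=0$ for all other $m\in J$.

\begin{lemma}
\label{lemma:gap}
Let $S$ be a good module over $\calN_J$, and let $b$ be adjacent to $J$. Then $\Ind_JS\,(K_b)\preceq d(n,b)$, and $\Coind_JS\,(K_b)$ has cohomology in degrees $\ge d(n,b)+2$.
\end{lemma}

\begin{proof}
We prove the first statement by induction on the size of $J$, for both choices of $b$ at once. Let $a$ be the element of $J$ farthest from $b$, so that $J'=J\setminus\{a\}$ consists of the indices strictly between $a$ and $b$. Let $U$ be the cone of the map $\Ind_{J'}S\to S$ of modules over $\calN_J$. It vanishes on $\calN_{J'}$, so it is a module over $E_a=\End_{\calN/\calN_{J'}}(K_a)$. Applying $\Ind_J$ and evaluating at $K_b$ gives an exact triangle
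\[
\Ind_{J'}S\,(K_b)\longrightarrow\Ind_JS\,(K_b)\longrightarrow\Hom_{\calN/\calN_{J'}}(K_a,K_b)\otimes_{E_a}U(K_a).
\]
By Lemma \ref{lemma:bound}, the algebra $E_a$ lies in degrees $\le0$. If $U(K_a)$ lies in degrees $\le u$, it can thus be built from free $E_a$-modules with generators in degrees $\le u$. By Lemma \ref{lemma:bound} again, the third term is then $\preceq u+d(a,b)$.

If $a=n$, then the first term vanishes and $U(K_a)=R$, so we can take $u=0$ and the claim follows. If $a\ne n$, then $S$ is good over $\calN_{J'}$, and both $a$ and $b$ are adjacent to $J'$. By induction the first term is $\preceq d(n,b)$. Since $S(K_a)=0$, the complex $U(K_a)$ is $\Ind_{J'}S\,(K_a)$ shifted down by one, so by induction we can take $u=d(n,a)$. The claim follows from the first inequality in (\ref{eqn:d}).

For the second statement, let $S^\vee=\Hom_R(S,R)$. The values of $S$ are perfect, so
\[
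\Coind_JS\,(K_b)=\Hom_R(C,R),\qquad C=S^\vee\otimes_{\calN_J}\Hom(K_b,-).
\]
The argument above, applied to the opposite category, gives $C\preceq d(b,n)$. Hence $\Hom_R(C,R)$ lies in degrees $\ge-d(b,n)-1$. Its cohomology in that lowest degree consists of the homomorphisms from a torsion module to $R$, and so it is zero. Finally, $-d(b,n)\ge d(n,b)+2$ by the second inequality in (\ref{eqn:d}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:S}]
There is a good module for $J=\{n\}$. Suppose that $S$ is a good module over $\calN_J$, let $b$ be adjacent to $J$, and write $d=d(n,b)$. The interval $J$ consists of the indices strictly between its two neighbors, so by Lemma \ref{lemma:bound} the algebra $E_b=\End_{\calN/\calN_J}(K_b)$ lies in degrees $\le0$. Modules over $E_b$ can therefore be truncated.

Let $U$ be the cone of the canonical map $\Ind_JS\to\Coind_JS$ of modules over $\calN_{J\cup\{b\}}$. It vanishes on $\calN_J$, so it is an $E_b$-module. Define $\widetilde S$ to be the fiber of the composite
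\[
\Coind_JS\longrightarrow U\longrightarrow\tau^{\ge d+2}U .
\]
Then $\widetilde S$ restricts to $S$. By Lemma \ref{lemma:gap}, the complex $\Ind_JS\,(K_b)$ lies in degrees $\le d+1$ and the complex $\Coind_JS\,(K_b)$ lies in degrees $\ge d+2$. The composite is thus an isomorphism at $K_b$. So $\widetilde S(K_b)=0$, and $\widetilde S$ is good. Extending alternately to the left and to the right gives a compatible sequence of modules on an increasing sequence of subcategories, and hence a module $S_n$ on their union.

For uniqueness, let $S$ and $S'$ be good modules over $\calN_{J\cup\{b\}}$. The fiber of the restriction map from $\Hom(S,S')$ to $\Hom_{\calN_J}(S,S')$ is $\Hom_{E_b}(U_1,U_2)$, where $U_1$ is the cone of $\Ind_JS\to S$ and $U_2$ is the fiber of $S'\to\Coind_JS'$. By Lemma \ref{lemma:gap}, these lie in degrees $\le d$ and $\ge d+3$. The fiber of the restriction map thus lies in degrees $\ge3$, so an isomorphism over $\calN_J$ extends to a map over $\calN_{J\cup\{b\}}$. This map is an isomorphism, because both modules vanish on $K_b$. Passing to the union proves uniqueness.
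\end{proof}

This completes the proof of Theorem \ref{theorem:main}.

\section{Inverting $H$}
\label{sec:lee}

We invert $H$ and split idempotents, following Bar-Natan and Morrison \cite{BNM}. Each edge of a diagram now carries complementary idempotents $x/H$ and $(H-x)/H$, which we call \emph{labels}. Shade the diagram in checkerboard fashion, leaving the region at the inner boundary unshaded. An orientation gives an edge the first label if the shaded region is on its left, and the second label otherwise.

Decompose the complex of a crossing according to the labels at its four ends. If the labels are all equal, then the saddle is invertible and the summand is contractible. There are four other nonzero summands, one for each orientation of the crossing, and each is a labeled oriented resolution. Hence
\begin{equation}
\label{eqn:lee}
[L]\cong\bigoplus_o[L]_o,
\end{equation}
where $o$ runs over the orientations of $L$ and $[L]_o$ is a shift of the labeled oriented resolution. The same decomposition holds for tangles in a rectangle.

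\begin{proof}[Proof of Theorem \ref{theorem:lee}]
In $[L]_o$ we can delete a labeled contractible circle. We can also merge two adjacent essential circles with opposite orientations, since they have the same label. Thus, up to shift, $[L]_o$ depends only on the class $\nu\in H_1(V)=\Z$ of the orientation $o$. Suppose that $L$ is nonempty, and compare it with $\widehat B_{|\nu|}$. The pair of orientations $\pm o$ contributes to the homology of $C_n(L)\otimes R[H^{-1}]$ a free summand $\Lambda(L,\pm o)$, whose rank is that of $C_n(\widehat B_{|\nu|})$. By Theorem \ref{theorem:main} and the isotopies from $\widehat B_m$ to $\widehat B_{|m-p|}$, this rank is the number of signs for which $\pm\nu\equiv n\pmod p$. The empty link is covered by Theorem \ref{theorem:main}(3). This proves (1).

For an oriented framed link $L$, let $\lambda\in\Q$ be the linking number in $L(p,q)$ of $L$ with its pushoff. It equals the writhe of a diagram plus a function of the class of $L$ in $H_1(V)$. The complex $\overline C_n(L)=C_n(L)[\frac\lambda2,\frac{3\lambda}2]$ is therefore an invariant of the unframed oriented link. Given a knot $K$, choose $0\le n\le p/2$ so that $K$ represents $\pm n$. By (1), the homology of $\overline C_n(K)\otimes\F$ modulo torsion is a free $\F[H]$-module of rank one or two. We define $s(K)$ to be the mean quantum grading of a homogeneous basis. For a knot in a ball, Theorem \ref{theorem:main} shows that this is the usual definition of the Rasmussen invariant.

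A cobordism in $L(p,q)\times[0,1]$ can be cut into isotopies, births, deaths, and oriented saddles in $V$, and moves from $T\cup\gamma_0$ to $T\cup\gamma_1$. Each piece gives a map on $\overline C_n$ whose quantum grading is the Euler characteristic of the piece. We claim that its component $\Lambda(L,\pm o)\to\Lambda(L',\pm o')$ is an isomorphism if some orientation of the piece restricts to $\pm o$ and $\pm o'$, and is zero otherwise.

For births, deaths, and saddles, the claim follows from (\ref{eqn:lee}). The isomorphisms for isotopies in $V$ commute with dots placed away from the move, so they preserve labels. The summand $\Lambda(L,\pm o)$ is determined by which pairs of edges have equal labels. The isomorphisms $F_0[T\cup\gamma_0]\cong\Phi[T]\cong F_1[T\cup\gamma_1]$ commute with dots on $T$ by Lemma \ref{lemma:drag}, and dragging an end does not change the shading near $T$. So the claim holds for the remaining move as well.

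A connected oriented cobordism from $K$ to $K'$ has only one orientation up to sign. After we invert $H$, the composite map is thus a single product of isomorphisms. It has quantum grading $-2g$, and its determinant on homology modulo torsion is a nonzero homogeneous element of $\F[H]$. Since $H$ has negative quantum grading, we obtain $s(K')\ge s(K)-2g$. Reversing the cobordism gives the other inequality.
\end{proof}

\appendix

\section{The functor $M$}
\label{appendix:meridian}

To finish the proof of Lemma \ref{lemma:drag}, we construct a bimodule autoequivalence of $K^b\bP_2$ that adds the loop $M$. Its trace is the required functor. We fix signs using Lee's generators, as in \cite{Blanchet,Sano}, and we obtain the higher coherences from the vanishing of higher morphisms, as in \cite{LMRSW}.

Move $P$ to the bottom of the rectangle and $Q$ to the top, so that $\bP_2(m,m')=\bB(m+1,m'+1)$. A planar tangle $Z\in\bB(m,m')$ then acts through the tangle $Z^+$ obtained by adding a vertical strand on the right. Let $J_m$ be the pure braid on $m+1$ strands in which the last strand passes leftward over the others and returns under them. We want $M$ to be $D\mapsto\BN{J_{m'}D}$. This is an equivalence on each $K^b\bP_2(m,m')$, and it commutes with the action of $\bB$ from below.

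For the action from above, slide $Z$ through the loop to obtain a homotopy equivalence
\[
\psi_Z:\BN{J_{m'}Z^+}\longrightarrow\BN{Z^+J_m}.
\]
A dot on $Z$ passes two crossings during the slide, so $\psi_Z$ commutes with it up to homotopy. Bar-Natan proved that tangle cobordisms that are isotopic rel boundary induce the same map up to homotopy and sign \cite[Section 8]{BN}. Hence
\begin{equation}
\label{eqn:psi}
\psi_{Z'Z}\simeq\pm(Z'^+\psi_Z)\circ(\psi_{Z'}Z^+),\qquad
\psi_{Z_2}\circ(J_{m'}f^+)\simeq\pm(f^+J_m)\circ\psi_{Z_1},
\end{equation}
where $f:Z_1\to Z_2$ is a planar isotopy, birth, death, or saddle.

\begin{lemma}
The signs of the maps $\psi_Z$ can be chosen so that both signs in (\ref{eqn:psi}) are positive.
\end{lemma}

\begin{proof}
Set $H=1$, so that $A$ is the product of the Frobenius algebras $\Z x$ and $\Z(1-x)$. On $\Z x$ every cobordism acts as the identity. Define a functor $\Gamma$ from planar tangles to abelian groups by assigning $A$ to each circle and $\Z x$ to each arc, and by giving the label $x$ to every component of a cobordism that meets an arc. Labeling each newly formed circle by $x$ gives products $\Gamma(Z')\otimes\Gamma(Z)\to\Gamma(Z'Z)$ that are natural and associative. They extend to complexes.

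Since $J_m$ is pure, exactly one of its orientations has the label $x$ at every end. By the decomposition (\ref{eqn:lee}), whose proof did not use $M$, the homology of $\Gamma\BN{J_m}$ is $\Z$. It is generated by the labeled oriented resolution. For a diagram obtained by stacking $J_m$ with planar tangles, let $\zeta$ be the product of this generator with the elements that label all components of the planar tangles by $x$. By the same decomposition, $\zeta$ generates the summand of the homology on which all dots on the planar tangles act as the identity, and this summand is $\Z$.

The equivalence $\psi_Z$ commutes with these dots, so it sends $\zeta$ to $\pm\zeta$. Choose its sign so that it sends $\zeta$ to $\zeta$. By naturality of the products, both maps in the first equation of (\ref{eqn:psi}) then send $\zeta$ to $\zeta$. The cobordism $f$ sends the labeling by $x$ to the labeling by $x$, plus possibly another labeling. So both maps in the second equation send $\zeta$ to an element in which $\zeta$ has coefficient one. Neither sign can be negative.
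\end{proof}

Thus $D\mapsto\BN{J_{m'}D}$ is a functor of bimodules from $\bP_2$ to the homotopy category of $K^b\bP_2$. Let $\calO\subset K^b\bP_2$ be the full additive subcategory of objects isomorphic to one in its image. The maps $\psi_Z$ show that $\calO$ is a sub-bimodule over $\bB$. Because $J_{m'}$ is invertible, the morphism complexes of $\calO$ are equivalent to those of $\bP_2$, and so have cohomology only in degree zero. Hence $\calO$ is equivalent, as a bimodule, to its homotopy category. Our functor therefore lifts to a coherent bimodule functor $\bP_2\to\calO\subset K^b\bP_2$, and this extends to $K^b\bP_2$ by the universal property of the stable envelope. The extension is given by stacking with $\BN{J_{m'}}$, so it is an equivalence.

\end{document}
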